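\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{exm}{Example}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\mm}[1]{\mathbf{#1}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{frontmatter}
\title{Completeness of the semicyclic quasilocal conservation laws in gapless $XXZ$ spin-$1/2$ chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
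We classify, at infinite temperature and for every $|\Delta|<1$, the extensive conserved quantities of the $XXZ$ spin-$1/2$ chain that change the magnetization or carry momentum. Their densities are only assumed to be square summable. Such quantities exist only for $\Delta=\cos(\pi l/m)$. They change the magnetization by $\pm m$, have momentum $\pi l$, and lie in the closed span of the semicyclic charges and their spin flips. The corresponding Mazur--Suzuki bound is therefore an equality, and we evaluate it for all local observables. We also prove completeness of the spin-flip odd charges at roots of unity, so that the fractal lower bound of Prosen and Ilievski is the exact infinite-temperature spin Drude weight there.
\end{abstract}
\end{frontmatter}

\section{Introduction}

The subject of this paper is the set of extensive conserved quantities of the Heisenberg $XXZ$ spin-$1/2$ chain in its gapless regime, $\Delta=\cos\eta$. Any family of such quantities bounds the time average of an autocorrelation function from below, through the Mazur--Suzuki inequality \cite{mazur}. The bound is an equality only if no relevant conserved quantity has been left out. The algebraic Bethe ansatz produces the charges, but does not tell whether this is the case.

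At roots of unity, $\eta=\pi l/m$, the quantum group $U_q(\mathfrak{sl}_2)$ supplies two special families. Highest-weight representations give charges that are odd under spin flip \cite{pro11,PI,pro14,pereira}, from which Prosen and Ilievski \cite{PI} obtained a fractal lower bound on the spin Drude weight. It agrees with hydrodynamic and thermodynamic Bethe ansatz calculations \cite{ghd}, and deciding rigorously whether it is saturated was posed as a problem in Ref.~\cite{pro14}. Zadnik, Medenjak and Prosen \cite{ZMP} used semicyclic representations to construct, for even $l$, quasilocal charges that change the magnetization, and reduced the resulting bound to a Fredholm equation. These charges cause persistent oscillations in a magnetic field \cite{MBJ,MPZ}. In Ref.~\cite{MPZ} their completeness is assumed and tested numerically. Semicyclic transfer matrices have since been studied at all roots of unity \cite{miao}, and were recently shown to generate the Onsager algebra \cite{VMY}. All these works construct conserved quantities. We know of no earlier proof that there are no further ones.

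Here we prove that both families are complete, in the Hilbert space of pseudolocal charges \cite{doyon} at infinite temperature. The proof measures a conserved quantity by scattering an auxiliary spin through it. The squared norm of the response is a positive harmonic function of the rapidity of the auxiliary spin, and fusion relations determine its boundary values. We borrow the scattering theory of quantum Markov chains from K\"ummerer and Maassen \cite{KM}, the fusion hierarchy at roots of unity from Refs.~\cite{TS,KSS}, and the idea of one estimate from Kato's theory of smooth operators \cite{kato66}.

In the second section we describe the model and the representations that we need. In the third section we write down the charges at all roots of unity and state the result, which is proved in the fourth section. In section 5 we solve the Fredholm problem and obtain exact Drude weights.

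\section{The model and representations of $U_q(\mathfrak{sl}_2)$}

\subsection{Anisotropic Heisenberg model and extensive operators}

On the infinite chain let
\[
H=\sum_x h_{x,x+1},\qquad h=2\sigma^+\otimes\sigma^-+2\sigma^-\otimes\sigma^++\Delta\,\sigma^z\otimes\sigma^z ,
\]
with $\Delta=\cos\eta$ and $0<\eta<\pi$. We put $q=e^{i\eta}$ and $s_k=\sin k\eta$. At a root of unity we write $\eta=\pi l/m$ with $l,m$ coprime, so that $q^m=(-1)^l$. Traces and partial traces are normalized unless stated otherwise, and $(a,b)=\tr(a^\dagger b)$. The letters $c,C$ denote positive constants.

Let $\tau$ be the shift to the right, and fix a phase $z$. A traceless local operator $b$ represents the extensive operator $\sum_xz^x\tau^xb$. The scalar product per site is
\[
(a,b)_z=\sum_xz^x(a,\tau^xb).
\]
Let $\cK$ be the Hilbert--Schmidt completion of the local operators on the sites $1,2,\dots$ On $\cK$ the shift is an isometry, and $\tau^*$ traces out the first site and shifts back. Put $\Pi=1-\tau\tau^*$. The space $\cE=\Pi\cK$ of \emph{densities} is spanned by the Pauli strings that begin at site $1$. Every nontrivial string has exactly one translate in $\cE$, so $\cE$ is the completion for $(\cdot,\cdot)_z$. We write $\hat b\in\cE$ for the class of $b$. Thus $\widehat{\tau b}=\bar z\hat b$, and $\hat b=\Pi\sum_{n\ge0}\bar z^n\tau^{*n}b$ for local $b\in\cK$.

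By the Lieb--Robinson bound \cite{LR}, a translation invariant Hamiltonian of finite range generates a unitary group on $\cE$. A vector is invariant if and only if it is orthogonal to the classes of all commutators of that Hamiltonian with local operators.

\begin{defin}
The space $\cQ_z\subset\cE$ of \emph{conserved quantities} consists of the vectors invariant under the evolution generated by $H$. Its subspace $\cQ_{z,M}$ consists of those $w$ with $[\frac12\sum_x\sigma^z_x,w]=Mw$.
\end{defin}

Quasilocal charges, whose densities decay exponentially with the length of the string, are a special case. If $\mathbb P$ projects onto $\cQ_z$, the mean ergodic theorem gives the generalized Drude weight
\begin{equation}\label{drude}
\mathcal D_z(a):=\lim_{T\to\infty}\frac1T\int_0^T(a,a(t))_z\,dt=\|\mathbb P\hat a\|^2 .
\end{equation}
The thermodynamic limit is taken before the time average. A Mazur--Suzuki bound replaces $\mathbb P$ by the projection onto the span of some known charges.

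\subsection{Lax operators and fusion}

Given matrices with $[\mm S^z,\mm S^\pm]=\pm\mm S^\pm$ and $[\mm S^+,\mm S^-]=\sin(2\eta\mm S^z)/\sin\eta$, the Lax operator is
\[
\mm L(\varphi)=\begin{pmatrix}\sin(\varphi+\eta\mm S^z)&\sin\eta\;\mm S^-\\ \sin\eta\;\mm S^+&\sin(\varphi-\eta\mm S^z)\end{pmatrix}.
\]
We write $\varphi=\varphi_0-i\lambda$ and call $\lambda$ the rapidity. By $L\otimes L'$ we mean the tensor product in the auxiliary spaces and the matrix product in the physical space. Let $\mm L_d(\omega)$ be $\mm L(\omega+\eta/2)$ in the $d$-dimensional representation
\[
\mm S^z=\sum_{k=0}^{d-1}\Big(\frac{d-1}2-k\Big)\ket k\bra k,\qquad
\mm S^-=(\mm S^+)^T=\sum_{k=1}^{d-1}\frac{\sqrt{s_ks_{d-k}}}{\sin\eta}\ket k\bra{k-1},
\]
with equal square roots for $k$ and $d-k$. It commutes with $F\otimes\sigma^x$, where $F\ket k=\ket{d-1-k}$ is the \emph{flip}. We use four standard facts.

\smallskip\noindent(F1) \emph{Sutherland's equation} \cite{suth}. If $\partial_x$ differentiates the rapidity at site $x$, then
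\[
i[h_{1,2},L_2L_1]=c_0(\partial_2-\partial_1)L_2L_1 .
\]
The constant $c_0\neq0$ is real and depends only on $\eta$. The equation also holds for scalar multiples and tensor products of Lax operators.

\smallskip\noindent(F2) \emph{Local charges} \cite{boost}. Let $B=\sum_xx\,h_{x,x+1}$, $H_2=H$ and $H_{n+1}=i[B,H_n]$. The $H_n$ are commuting, translation invariant Hamiltonians of finite range. Up to constants, they are the logarithmic derivatives at $\lambda=0$ of the transfer matrix of $\mm L_2(-i\lambda)$.

\smallskip\noindent(F3) \emph{The $R$-matrix} \cite{fusion}. Suppose $s_1\cdots s_{d-1}\ne0$, and let $L(\lambda)=\mm L_d(\omega_0-i\lambda)$. There is a meromorphic matrix $\check R(u)$ with
\[
\check R(\lambda_1-\lambda_2)\,L(\lambda_1)\otimes L(\lambda_2)=L(\lambda_2)\otimes L(\lambda_1)\,\check R(\lambda_1-\lambda_2).
\]
It preserves the weights and fixes the vectors of highest and lowest weight. It satisfies $\check R(0)=1$ and $\check R(u)\check R(-u)=1$. Its poles lie in $\pm ik\eta+i\pi\mathbb Z$ with $0<k<d$. (For generic $\eta$ the poles are read off from the spectral decomposition. The fusion formula shows that no poles in $\eta$ alone arise under the stated condition.)

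\smallskip\noindent(F4) \emph{Fusion.} Say that two Lax operators have the same class if every word in $\mm S^z$ and in their entries, taken at arbitrary shifts of the rapidity, has the same unnormalized trace for both. Direct sums and tensor products define sums and a commutative product of classes. If $[d;\omega]$ is the class of $\mm L_d(\omega)$, then for $d>j\ge1$
\begin{equation}\label{Tsys}
[d;\omega+\tfrac{j\eta}2]\,[d;\omega-\tfrac{j\eta}2]=[d+j;\omega]\,[d-j;\omega]+[j;\omega+\tfrac{d\eta}2]\,[j;\omega-\tfrac{d\eta}2].
\end{equation}
For generic $\eta$ this expresses an exact sequence of Chari and Pressley \cite{CP}, see section 3 of Ref.~\cite{KSS}. It holds for all $\eta$ because the traces are entire in $\eta$.

\subsection{Unitary representations at roots of unity}\label{sec:unitary}

Let $\eta=\pi l/m$. Start from the two \emph{initial} fractions $0/1$ and $1/1$, form their mediant, keep the subinterval that contains $l/m$, and repeat until $l/m$ is reached. We call the mediants \emph{nodes}. The first node is $1/2$ and the last is $l/m$. Their denominators are the Takahashi--Suzuki numbers \cite{TS}.

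For $r=\nu/d$ put $\kappa_r=d\eta-\pi\nu$. A node $r$ has two parents $r',r''$, with denominators $j$ and $j'=d-j$, which we label so that $|\kappa_{r'}|\le|\kappa_{r''}|$. The numbers $\kappa_{r'},\kappa_{r''}$ have opposite signs and sum $\kappa_r$. If $r\ne l/m$, the next node $r^+$ is the mediant of $r$ and $r'$. Put
\[
t_r=|\kappa_{r'}|/2\le\pi/4,\qquad \Sigma_r=\{\lambda:|\im\lambda|<t_r\}.
\]
The parents define a basis of $\mathbb Z^2$, and no fraction with denominator below $d$ lies strictly between them. Hence
\begin{equation}\label{farey}
j|\kappa_{r''}|+j'|\kappa_{r'}|=\pi,\qquad \min_{0<k<d}\operatorname{dist}(k\eta,\pi\mathbb Z)=2t_r,\qquad (-1)^{\nu-1}s_ks_{d-k}>0
\end{equation}
for $0<k<d$. The last inequality follows from $\lfloor k\eta/\pi\rfloor=\lfloor k\nu/d\rfloor$. If $r'$ is a node, then also
\begin{equation}\label{inside}
|\kappa_r|<|\kappa_{r''}|\le 2t_{r'} .
\end{equation}
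Indeed, just after $r'$ is created the other endpoint has $|\kappa|=2t_{r'}$, and this value only decreases while $r'$ remains an endpoint.

For nodes and initial fractions define
\[
L_r(\lambda)=\mm L_d\big(\tfrac\pi2(1-\nu)-i\lambda\big),\qquad e_\pm=\cosh(\lambda\pm i\kappa_r/2).
\]
Conservation of the total weight splits $L_r$ into two equal scalars $e_+$ and $d-1$ blocks of size two. Using the last part of \eqref{farey} in each block, one finds
\begin{equation}\label{unit}
L_r(\bar\lambda)^\dagger L_r(\lambda)=e_+e_-,\qquad \det L_r(\lambda)=\pm e_+^{d+1}e_-^{d-1}.
\end{equation}
For a node, $e_\pm$ do not vanish on the closure of $\Sigma_r$. For real $\lambda$ the operator $L_r(\lambda)$ is a multiple of a unitary. The operator $L_{1/2}(\lambda)=\mm L_2(-i\lambda)$ is defined and has these unitarity properties for every $\eta$, and $L_{1/2}(0)$ is a multiple of the swap.

We need the class of $L_r(\theta+it_r)\otimes L_r(\theta-it_r)$ for real $\theta$. Take $\omega=\frac\pi2(1-\nu-\nu')-i\theta$ in \eqref{Tsys}, where $r'=\nu'/j$. A shift of $\omega$ by $\pi$ only changes the sign of the Lax operator, up to similarity. For $r\ne l/m$ we therefore get two summands, each up to a constant sign:
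\begin{equation}\label{two}
W_1:\ L_{r^+}(\theta)\otimes L_{r''}(\theta),\qquad
W_2:\ L_{r'}(\theta+\tfrac i2\kappa_r)\otimes L_{r'}(\theta-\tfrac i2\kappa_r).
\end{equation}
For $r=l/m$ the representation of dimension $m+j$ splits further, since $s_ks_{m+j-k}=0$ for $k=j$ and $k=m$. The middle piece is the representation of dimension $m-j$. The outer pieces have dimension $j$ and weights shifted by $\pm m/2$. This gives four summands,
\begin{equation}\label{four}
\begin{gathered}
W_1:\ L_{r''}(\theta)\otimes L_{r''}(\theta),\qquad W_2:\ L_{r'}(\theta)\otimes L_{r'}(\theta),\\
W_\pm:\ (\sigma^z)^l\,L_{r'}(\theta)\otimes L_{r''}(\theta),
\end{gathered}
\end{equation}
again up to constant signs. The weights of $W_\pm$ are shifted by $\pm m/2$, and their two signs differ by the factor $q^m$.

For a summand $W_i$ let $v_i(\theta)=\partial_\theta\arg\det/(2\dim W_i)$, with the determinant of its Lax operator. Then, for all real $\theta$,
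\begin{equation}\label{vel}
v_1\ne v_2,\qquad\text{and}\qquad v_\pm=(v_1+v_2)/2\quad\text{in case \eqref{four}}.
\end{equation}
To see this, put $\psi(\kappa)=\sin\kappa/(\cosh2\theta+\cos\kappa)$. By \eqref{unit}, each factor $L_r(\theta)$ contributes $\psi(\kappa_r)/d$. This settles case \eqref{four}, where $v_1$ and $v_2$ have opposite signs. In case \eqref{two} we have $v_2=(\psi(\kappa_{r^+})-\psi(\kappa_{r''}))/j$, and so
\[
v_1-v_2=\frac dj\Big(\frac{\psi(\kappa_{r''})}{j'}-\frac{\psi(\kappa_{r^+})}{j'+2j}\Big).
\]
This could only vanish if $\kappa_{r^+}$ had the sign of $\kappa_{r''}$. In that case $|\kappa_{r^+}|=|\kappa_{r''}|-2|\kappa_{r'}|$. Since $\psi(\kappa)/(\pi-\kappa)$ increases strictly on $(0,\pi)$, the first part of \eqref{farey} then gives $\psi(\kappa_{r^+})/\psi(\kappa_{r''})<1+2/j'$, so the difference is nonzero.

\section{Quasilocal conserved quantities}

\subsection{Construction}\label{sec:constr}

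Let $\eta=\pi l/m$, let $\lambda$ be real, and put $\tilde L=\mm L(\frac\pi2-i\lambda)/\cosh\lambda$. On the span of $\ket0,\dots,\ket m$ take $\mm S^z\ket k=-k\ket k$ and
\[
\mm S^-=\sum_{k=1}^{m-1}\frac{s_k}{s_1}\ket k\bra{k-1}+\ket m\bra{m-1},\qquad
\mm S^+=-\sum_{k=1}^{m-2}\frac{s_k}{s_1}\ket k\bra{k+1}.
\]
This is a semicyclic representation with its cycle cut open. The diagonal entries of $\tilde L$ at $\ket0$ and $\ket m$ are $1$ and $q^m$. Hence
\[
\phi_n=q^{mn}\bra m\tilde L_n\cdots\tilde L_1\ket0
\]
is the restriction to the sites $1,\dots,n$ of the extensive operator with $z=q^m$ and density
\begin{equation}\label{X}
X(\lambda)=\frac{\sin^2\eta}{\cosh^2\lambda}\sum_{n\ge m}q^{mn}\,\sigma^+_1\bra{m-1}\tilde L_{n-1}\cdots\tilde L_2\ket1\,\sigma^+_n .
\end{equation}
For even $l$ these are the charges of Ref.~\cite{ZMP}, up to normalization and a reflection of the chain. For odd $l$ they are staggered.

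For the second family \cite{PI,pro14,pereira}, use the span of $\ket0,\dots,\ket{m-1}$ with
\[
\mm S^z\ket k=(s-k)\ket k,\quad s_1\mm S^-\ket{k-1}=s_k\ket k,\quad s_1\mm S^+\ket{k+1}=\sin((2s-k)\eta)\ket k .
\]
Now let $\phi_n$ be the spin-flip odd part of $(i\eta)^{-1}\partial_s\bra0\tilde L_n\cdots\tilde L_1\ket0$ at $s=0$. It has $z=1$, and its density $Z(\lambda)$ is the odd part of
\begin{equation}\label{Z}
\tanh\lambda\;\sigma^z_1-\frac{2i\sin\eta}{\cosh^2\lambda}\sum_{n\ge2}\sigma_1^+\bra1\tilde L_{n-1}\cdots\tilde L_2\ket1\,\sigma^-_n ,
\end{equation}
where $s=0$ in $\tilde L$.

The norms are computed as in Refs.~\cite{pro14,ZMP}. Overlaps of the strings at rapidities $\lambda,\lambda'$ are matrix elements of powers of a tridiagonal matrix $\mm T$ on $\ket1,\dots,\ket{m-1}$, given by
\[
1-\mm T=\frac{\operatorname{diag}(s_k^2)\,\mm J}{2\cosh\lambda\cosh\lambda'} .
\]
Here $\mm J$ has $2\cosh(\lambda-\lambda')$ on the diagonal and $-1$ next to it. For $\lambda=\lambda'$ the matrix $\mm T$ is irreducible and substochastic, with a row sum below one, so the charges are quasilocal. From $(\mm J^{-1})_{k1}=\sinh((m-k)(\lambda-\lambda'))/\sinh(m(\lambda-\lambda'))$ we get
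\begin{equation}\label{gram}
\begin{aligned}
(X(\lambda),X(\lambda'))&=\frac{\sin^2\eta}2\,\frac{\tanh\lambda-\tanh\lambda'}{\sinh m(\lambda-\lambda')},\\
(Z(\lambda),Z(\lambda'))&=1-\frac{\tanh\lambda-\tanh\lambda'}{\tanh m(\lambda-\lambda')}.
\end{aligned}
\end{equation}

In both families, the partial trace of $\phi_n$ over an end site does not depend on the rapidity at that site. By (F1), the commutator of $\phi_n$ with the Hamiltonian of the sites $1,\dots,n$ is a multiple of $(\partial_n-\partial_1)\phi_n$. It is thus orthogonal to every operator supported away from the ends. Therefore $X(\lambda)\in\cQ_{q^m,m}$ and $Z(\lambda)\in\cQ_{1,0}$.

\subsection{The result}

\begin{theorem}\label{main}
Let $0<\eta<\pi$.
\begin{enumerate}
\item[(i)] If $(z,M)\ne(1,0)$, then $\cQ_{z,M}=0$ unless $\eta=\pi l/m$, $M=\pm m$ and $z=q^m$.
\item[(ii)] If $\eta=\pi l/m$, then $\cQ_{q^m,m}$ is the closed span of the $X(\lambda)$, $\lambda\in\RR$, and $\cQ_{q^m,-m}$ is its spin flip.
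\item[(iii)] If $\eta=\pi l/m$, then the spin-flip odd part of $\cQ_{1,0}$ is the closed span of the $Z(\lambda)$, $\lambda\in\RR$.
\end{enumerate}
\end{theorem}

\section{Completeness}

\subsection{Scattering of an auxiliary spin}

Let $W$ be a finite-dimensional auxiliary space and let $U\in\End(W\otimes\CC^2)$ be invertible. Scalar factors in $U$ will play no role, so we call $U$ unitary if a multiple of it is. Put $T_n=U_n\cdots U_1$ and $\cK_W=\End W\otimes\cK$. We regard $\cK$ and $\End W$ as subspaces of $\cK_W$. Let $E$ be the partial trace over $W$, and let $\cK_W^0=\ker E$. Define
\[
\cS u=\tau^*(U_1uU_1^{-1}),\qquad u\in\cK_W .
\]
Since $E\cS=\tau^*E$, this map sends both $\cE$ and $\cK^0_W$ into $\cK_W^0$. Let $\spr(U)$ be its spectral radius on $\cK_W^0$. If $\spr(U)<1$, then for $w\in\cE$ and for $b\in\cE$ supported on the first $n$ sites we define
\begin{equation}\label{Xi}
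\Xi w=\sum_{k\ge1}(\bar z\cS)^kw\in\cK_W^0,\qquad (b,\Theta w)=\big(b,T_n(w+\Xi w)T_n^{-1}\big).
\end{equation}
Both expressions are holomorphic in $U$. A similarity transformation in $W$ conjugates the first and leaves the second unchanged.

For unitary $U$ we have $\cS\cS^*=1$, and $\cS^{*n}(y\otimes b)=T_n^{-1}yT_n\,\tau^nb$. The norm of $\cS^n$ on $\cK^0_W$ is therefore the norm of the map $y\mapsto(1-E)T_n^{-1}yT_n$ on $\End W$. We call a unitary $U$ \emph{mixing} if $\spr(U)<1$ and $\spr(U^{-1})<1$. Equivalently, $(1-E)T_n^{\mp1}yT_n^{\pm1}\to0$ for all $y$, and the convergence is then exponential. Note that $\spr(U)<1$ implies that only scalars in $\End W$ commute with $U$.

\begin{lemma}\label{mix}
The operators $L_r(\theta)$ with real $\theta$ are mixing. Tensor products of mixing unitaries are mixing.
\end{lemma}

\begin{proof}
We use the pumping argument of Ref.~\cite{KM}. It suffices to find $n$ such that $E(T_n^{-1}yT_n)\neq0$ for all $y\ne0$. By duality, we must show that the smallest subspace of $\End W$ that contains $1$ and is stable under all maps $y\mapsto\tr_{\CC^2}U(y\otimes\sigma)U^{-1}$ is $\End W$. This subspace is closed under adjoints.

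For $\sigma=\ket\uparrow\bra\uparrow$ the map acts on diagonal matrices as a multiple of a Markov chain that moves only from $k$ to $k-1$ and is absorbed at $0$. So the subspace contains $\ket0\bra0$. The choice $\sigma=\ket\downarrow\bra\uparrow$ sends $\ket k\bra0$ to a nonzero multiple of $\ket{k+1}\bra0$. The choice $\sigma=\ket\downarrow\bra\downarrow$ sends $\ket k\bra{k'}$ to a multiple of itself plus a nonzero multiple of $\ket{k+1}\bra{k'+1}$. This gives all matrix units. The same proof applies to $U^{-1}$.

For a tensor product we have $T_n=T_n^{(1)}T_n^{(2)}$. Up to an arbitrarily small error, conjugation by $T^{(2)}_n$ turns $y$ into a fixed local operator that is trivial on the second auxiliary space. Conjugation by $T^{(1)}_n$ then makes it trivial on the first one as $n\to\infty$. The inverse is treated in the same way.
\end{proof}

For mixing $U$ the limit $\beta u=\lim_nT_nuT_n^{-1}$ exists and defines an isometry $\beta:\cK_W\to\cK$ with $\tau^*\beta=\beta\cS$. For local $u$ the convergence is exponential. The restriction $\alpha$ of $\beta$ to $\cK$ commutes with $\tau$, and $\alpha=\alpha^{(1)}\alpha^{(2)}$ for a tensor product. By \eqref{Xi}, $\Theta w=\Pi\beta(w+\Xi w)$, which equals $\widehat{\alpha w}$ for local $w$. Since $\tau^*\beta(w+\Xi w)=z\beta\Xi w$, we obtain
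\begin{equation}\label{cocycle}
\alpha w+\beta\Xi w=\Theta w+z\tau\beta\Xi w .
\end{equation}
Each side is a sum of two orthogonal vectors, so $\Theta$ is an isometry of $\cE$.

\begin{lemma}\label{add}
For a tensor product of two mixing unitaries, $\Theta=\Theta^{(1)}\Theta^{(2)}$. If $w$ is an eigenvector of $\Theta^{(2)}$, then $\|\Xi w\|^2=\|\Xi^{(1)}w\|^2+\|\Xi^{(2)}w\|^2$.
\end{lemma}

\begin{proof}
Put $u=\beta^{(1)}\Xi^{(1)}\Theta^{(2)}w+\alpha^{(1)}\beta^{(2)}\Xi^{(2)}w$. By \eqref{cocycle}, $(1-z\tau)u=\Theta^{(1)}\Theta^{(2)}w-\alpha w$. The traceless vector $u'=u-\beta\Xi w$ thus has $(1-z\tau)u'\in\cE$. This means $\tau^*u'=zu'$, which forces $u'=0$ because $\tau^{*n}u'\to0$. Both claims follow, as the two terms of $u$ are orthogonal.
\end{proof}

We write $\Xi_r(\theta)$ and $\Theta_r(\theta)$ for the operators attached to $L_r(\theta)$. For initial fractions $\Xi_r=0$ and $\Theta_r=1$. For $L_{1/2}(0)$ we have $\|\Xi w\|=\|w\|$.

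\subsection{The boost and a selection rule}

In this subsection $\eta$ is arbitrary.

\begin{lemma}\label{virial}
If $w\in\cQ_z$, then $\Theta_{1/2}(\theta)w=\bar zw$ for all real $\theta$.
\end{lemma}

\begin{proof}
Put $D_n=i[H_n,\cdot\,]$ and $D_B=i[B,\cdot\,]$. We first show, by a virial argument and induction on $n\ge2$, that all of $\cQ_z$ is invariant under the flow of $H_n$. Let $g=\exp(tD_2+t'D_n)$. By (F2),
\[
D_B\,\tau^xg=\tau^xg\,(D_B+xD_2+tD_3+t'D_{n+1})
\]
on local operators. All series that occur converge by the Lieb--Robinson bound. Take local traceless $a,b$, use that $D_B$ is skew for $(\cdot,\cdot)$, multiply by $z^x$ and sum over $x$. This gives
\begin{equation}\label{vir}
t\,(a,gD_3b)_z+t'(a,gD_{n+1}b)_z=O(1)-\partial_t\sum_xxz^x(a,\tau^xgb).
\end{equation}
The function $(a,gb)_z$ is bounded uniformly in $z,t,t'$. By Parseval's identity, so is the $\ell^2$ norm of the sequence $(a,\tau^xgb)$. For $0\le t,t'\le T$ this sequence decays exponentially outside $|x|\le CT$. Hence the sum in \eqref{vir} is $O(T^{3/2})$.

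Integrate \eqref{vir} over $[0,T]^2$ and divide by $T^3$. The right side tends to zero. By the induction hypothesis the joint invariant subspace of the two flows is $\cQ_z$. By the spectral theorem the left side therefore tends to $\frac12(\hat a,\mathbb P(\widehat{D_3b}+\widehat{D_{n+1}b}))$. The case $n=2$ gives $\mathbb P\widehat{D_3b}=0$, and then the general case gives $\mathbb P\widehat{D_{n+1}b}=0$. This completes the induction.

Now let $a\in\cE$ be local, and let $\alpha_\theta$ belong to $L_{1/2}(\theta)$. The exponential convergence of $T_naT_n^{-1}$ persists for slightly complex $\theta$, so $\widehat{\alpha_\theta a}$ is real-analytic in $\theta$. Since $L_{1/2}(0)$ is the swap, each Taylor coefficient of $\alpha_\theta a$ at $0$ is local. It agrees with the corresponding coefficient of $a$ conjugated by the transfer matrix on a long ring. By (F2) the Taylor series is $\tau\exp(\sum_{n\ge1}c_n\theta^nD_{n+1})a$ for some constants $c_n$. Thus $(w,\Theta_{1/2}(\theta)a)=\bar z(w,a)$ for all real $\theta$. As $\Theta_{1/2}(\theta)$ is an isometry, the claim follows.
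\end{proof}

\begin{lemma}\label{infty}
For every $w\in\cE$ we have $\|\Xi_{1/2}(\theta)w\|=o(e^{|\theta|})$ as $\theta\to\pm\infty$. If $\cQ_{z,M}\ne0$, then $z=\cos M\eta$.
\end{lemma}

\begin{proof}
Put $\epsilon=e^{-|\theta|}$. Up to a scalar, $L_{1/2}(\theta)=e^{\pm i\eta\mm S^z\sigma^z}+O(\epsilon)$, with diagonal entries even and off-diagonal entries odd in $\epsilon$. At $\epsilon=0$ the map $\cS$ annihilates $\cE$, so its norm on $\cE$ is $O(\epsilon)$.

Let $\gamma=\sin^2\eta/(\sinh^2\theta+\sin^2\eta)$, which is of order $\epsilon^2$. Under conjugation by $U^{\pm1}$, the operator $\sigma^z\otimes1$ passes the fraction $2\gamma(1-\gamma)$ of its squared norm to the terms $\sigma^\pm\otimes\sigma^\mp$. The operator $\sigma^\pm\otimes1$ passes the fraction $\gamma^2\cosh^2\theta\ge\gamma\sin^2\eta$ to $1\otimes\sigma^\pm$. The three traceless auxiliary components have different weights, so in repeated steps their squared norms evolve as a Markov chain with killing. For small $\epsilon$ this gives $\|\cS^n\|\le Ce^{-c\gamma n}$ on $\cK_W^0$. Hence $\|\Xi\|=O(1/\epsilon)$.

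For local $w$, the vector $\Xi w$ is a finite sum of terms $O(\epsilon)$ plus $(1-\bar z\cS)^{-1}y$, where $y=O(\epsilon)$ is a traceless $2\times2$ matrix. On such matrices $\cS\sigma^z=(1-\gamma)\sigma^z$ and $\cS\sigma^\pm=(\cos\eta+o(1))\sigma^\pm$. The $\sigma^z$ component of $y$ is even in $\epsilon$, hence $O(\epsilon^2)$, and it vanishes if $w$ has charge $M\neq0$. So $\Xi w$ is bounded, and the first claim follows by density.

If $(z,M)\ne(1,0)$, the same computation gives $\Xi w\to0$ for local $w$ of charge $M$. Then \eqref{Xi} shows that $\Theta_{1/2}(\theta)\to\cos M\eta$ weakly on this sector. Now apply Lemma~\ref{virial}.
\end{proof}

This proves Theorem~\ref{main} when $\eta/\pi$ is irrational. From now on $\eta=\pi l/m$.

\subsection{Complex rapidities}

Fix a node $r$ and write $L_r(\lambda_1,\lambda_2)=L_r(\lambda_1)\otimes L_r(\lambda_2)$. By (F3) and \eqref{farey}, $\check R(\lambda_1-\lambda_2)$ is holomorphic and invertible on $\Sigma_r^2$.

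\begin{lemma}\label{strip}
(a) For $|t|<t_r$ the matrix $G(t)=\check R(2it)$ is positive definite and commutes with the flip, and $G^{1/2}L_r(\theta+it,\theta-it)G^{-1/2}$ is unitary.

(b) We have $\spr(L_r(\lambda_1,\lambda_2))<1$ on $\Sigma_r^2$.

(c) For the unitary in (a), $\|(1-\bar z\cS)^{-1}\|\le C/(t_r-|t|)$ on $\cK_W^0$, locally uniformly in $\theta$.
\end{lemma}

\begin{proof}
(a) For real $u$ the matrix $\check R(u)$ intertwines two mixing unitaries. It is therefore unique up to a scalar, and by its normalization it is unitary and commutes with the flip. Continuing $\check R(u)^\dagger=\check R(-u)$ shows that $G$ is Hermitian. It is invertible and $G(0)=1$, so it is positive. By (F3) and \eqref{unit}, $L=L_r(\theta+it,\theta-it)$ satisfies $L^\dagger GL=|e_+e_-|^2G$.

(b) The operator $L_r(\bar\lambda_1,\bar\lambda_2)\otimes L_r(\lambda_1,\lambda_2)$ is similar, through an $R$-matrix, to a product of two operators as in (a). Its map $\cS$ is thus power bounded. The partial trace over the first two factors is onto and intertwines this map with that of $L_r(\lambda_1,\lambda_2)$. Hence $\spr\le1$ on $\Sigma_r^2$. The logarithm of the spectral radius of a holomorphic family is plurisubharmonic \cite{ves}, and it is negative at real points by Lemma~\ref{mix}. The maximum principle gives (b).

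(c) Apply the three circles inequality to the function $\log\spr L_r(\theta+\xi,\theta-\xi)$ on $|\xi|<t_r$. It gives $\spr\le1-\epsilon$ at $\xi=it$, with $\epsilon=c(t_r-|t|)$. On $\cK_W^0$ define $\mathcal M$ by $\cS(Y\otimes1)\cS^*=\mathcal M(Y)\otimes1$, where $Y$ acts on traceless matrices. Then $\mathcal M$ is a completely positive contraction of a finite-dimensional space, and $\|\mathcal M^n\|=\|\mathcal M^n(1)\|=\|\cS^n\|^2$.

The map $V=\epsilon(1+\epsilon-\mathcal M)^{-1}$ has norm at most $1$ and eigenvalues of modulus at most $1/2$. By Cramer's rule, $\epsilon(1-\mathcal M)^{-1}=V(1-V)^{-1}$ is bounded in terms of the dimension alone. Since $\mathcal M^n(1)$ decreases with $n$, we get $n\|\cS^n\|^2\le C/\epsilon$. So $\|\cS^n\|\le1/2$ for $n\ge4C/\epsilon$, and summing the Neumann series gives (c).
\end{proof}

\subsection{The edge of the strip}

Put $t=t_r-\delta^2$. The Hermitian family $G(t)$ is meromorphic at $t_r$. By Rellich's theorem \cite[Ch.~II, \S6]{kato} there is a unitary $O(t)$, analytic at $t_r$, with
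\[
OGO^\dagger=\Lambda^2,\qquad \Lambda=\sum_k\delta^{n_k}g_k(t)\,\pi_k .
\]
Here $n_k\in\mathbb Z$, the $g_k$ are analytic and positive, and the $\pi_k$ are constant orthogonal projections. Both $O$ and the $\pi_k$ commute with $\mm S^z$ and the flip. Let $U_\delta(\theta)$ be $\Lambda O\,L_r(\theta+it,\theta-it)\,O^\dagger\Lambda^{-1}$, divided by the positive scalar that makes it unitary. It is meromorphic in $\delta$ and bounded, hence analytic at $\delta=0$. Moreover,
\[
U_{-\delta}=\Gamma U_\delta\Gamma,\qquad \Gamma=\sum_k(-1)^{n_k}\pi_k .
\]
We call a matrix \emph{odd} if it anticommutes with $\Gamma$. Expanding $U_\delta=U_0+\delta U_1+\cdots$, we see that $U_1$ is odd. We write $\cS_\delta=\cS_0+\delta\cS_1+\cdots$ and $\Xi_\delta$ for the maps attached to $U_\delta$.

The entries of a unitary generate a $*$-algebra, and traces of words are continuous in $\delta$. So $U_0(\theta)$ is the orthogonal sum of unitary forms $U^i(\theta)$ of the summands \eqref{two} or \eqref{four}, in a basis independent of $\theta$. Each summand has $\spr<1$, by Lemmas~\ref{mix} and \ref{strip} together with \eqref{inside}, and is therefore irreducible. By \eqref{vel} and their weights, the summands are pairwise inequivalent, so $\Gamma$ is a sign on each. The flip preserves $v_i$ and reverses weights. Thus it fixes $W_1$ and $W_2$ and exchanges $W_\pm$, which consequently have the same sign. In particular, \emph{summands of opposite sign have different $v_i$}.

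Suppose that $p\in\End W$ satisfies $\cS_0p=\zeta p$ with $|\zeta|=1$. Since $\cS_0$ is a conjugation followed by a projection, $U_0p=\zeta pU_0$. By irreducibility, each block of $p$ is then a multiple of a unitary. For $m>2$ the dimensions of the summands are $d^2-j^2\ne j^2$ in case \eqref{two}, and $j'^2,j^2,jj',jj'$ with $j\neq j'$ in case \eqref{four}. So $p$ is a combination of the following matrices:
\begin{equation}\label{list}
\begin{aligned}
&\text{the projections onto the summands},&&\zeta=1,\ \text{weight }0;\\
&\text{the two identifications }W_\mp\to W_\pm,&&\zeta=q^m,\ \text{weight }\pm m .
\end{aligned}
\end{equation}
For $m=2$ all summands are one-dimensional, and $G$ has eigenvalues $1$, $1$ and $(1\pm\sin2t)/\cos2t$. Thus $\Gamma=1$ on $W_\pm$, where $U_0\propto\sigma^z$, and $\Gamma=-1$ on $W_1,W_2$, where $U_0\propto1$. The only solutions besides \eqref{list} connect $W_1$ and $W_2$. For a given $\zeta$ they occur only at isolated $\theta$, by \eqref{vel}. In all cases, \emph{$\cS_0$ has spectral radius less than one on odd matrices}.

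The following proposition is the main estimate. It holds for every density, whether conserved or not.

\begin{prop}\label{edge}
For $w\in\cE$ put $u_0=\bigoplus_i\Xi^iw$, where $\Xi^i$ belongs to $U^i(\theta)$. As $\delta\to0$,
\[
\Xi_\delta w\longrightarrow u_0+\Phi_rw\qquad\text{in }L^2_{\rm loc}(d\theta;\cK_W).
\]
For almost all $\theta$, the term $\Phi_rw(\theta)$ is a traceless combination of the matrices \eqref{list} with $\zeta=z$. In particular it is orthogonal to $u_0$.
\end{prop}

\begin{proof}
We first prove that, on every sufficiently short interval of $\theta$ and for small $\delta$,
\begin{equation}\label{smooth}
\int\|\Xi_\delta w\|^2\,d\theta\le C\|w\|^2 .
\end{equation}

\emph{Step 1: two changes of basis.} Unitary changes of basis in $W$ do not affect $\|\Xi_\delta w\|$. First conjugate $U^i$ by a unitary $g(\theta)$ with $\partial_\theta g=gx$. Up to conjugation by $g$, this adds $(1-\cS_0)x$ to $\tr_{\CC^2}(\partial_\theta U^i\,(U^i)^{-1})$. Since $1-\cS_0$ is invertible on traceless matrices in $\End W_i$, an analytic anti-Hermitian $x(\theta)$ makes this partial trace a scalar. The scalar is then $iv_i$. On $\operatorname{Hom}(W_k,W_i)\otimes\cK$ we now have
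\begin{equation}\label{mourre}
(\partial_\theta\cS_0)\,\cS_0^*=i(v_i-v_k).
\end{equation}
Next conjugate $U_\delta$ by $e^{\delta x}$, with $x(\theta)$ odd and anti-Hermitian. This adds $(1-\cS_0)x$ to the odd matrix $\tr_{\CC^2}(U_1U_0^{-1})$, so we can make the latter vanish. As $\cS_1\cS_0^*$ is the commutator with that matrix, we obtain
\begin{equation}\label{normal}
\cS_1=\cS_1N,\qquad N=1-\cS_0^*\cS_0 .
\end{equation}
Note that $N$ is an orthogonal projection.

\emph{Step 2: comparison with a damped problem.} Put
\[
e=\bar z\cS_1(w+u_0),\qquad A=(1-\delta^2)\bar z\cS_0,\qquad u_1=(1-A)^{-1}e .
\]
The vectors $e$ and $u_1$ are odd. Using $(1-\bar z\cS_0)u_0=\bar z\cS_0w$ and \eqref{normal}, we find
\[
(1-\bar z\cS_\delta)(\Xi_\delta w-u_0-\delta u_1)=\delta^2\bar z\cS_1Nu_1+O(\delta^2\|w\|+\delta^3\|u_1\|).
\]
Both sides lie in $\cK_W^0$, so Lemma~\ref{strip}(c) gives
\begin{equation}\label{comp}
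\|\Xi_\delta w\|\le C\big(\|w\|+\delta\|u_1\|+\|Nu_1\|\big).
\end{equation}
On the other hand, for $\delta^2\le1/2$,
\[
\delta^2\|u_1\|^2+\tfrac14\|Nu_1\|^2\le\|u_1\|^2-\|Au_1\|^2\le2\re\big(e,(1-A)^{-1}e\big).
\]

\emph{Step 3: integration over $\theta$.} We treat each odd block separately. There $v_i\ne v_k$, and by \eqref{mourre} the holomorphic continuation of $\cS_0$ satisfies
\[
\cS_0\cS_0^*=1-2(v_i-v_k)\im\theta+O((\im\theta)^2).
\]
So $\cS_0$ is a contraction on a thin rectangle on one side of a slightly larger interval, and a strict contraction in its interior. For a fixed vector $e_0$, the function $\re(e_0,(1-A)^{-1}e_0)$ is nonnegative and harmonic on the rectangle. At the centre it is at most $C\|e_0\|^2$, uniformly in $\delta$. The harmonic measure has a density bounded below on our interval, so the integral of this function over the interval is at most $C\|e_0\|^2$.

Finally, $e$ is analytic in $\theta$, with Taylor coefficients of norm at most $C^{n+1}\|w\|$. The form $\int\re(e,(1-A)^{-1}e)\,d\theta$ is nonnegative, so its square root obeys the triangle inequality. Summing the Taylor series on a short interval proves \eqref{smooth}.

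\emph{Step 4: the limit.} By \eqref{smooth} it is enough to treat local $w$. Then $A^ne$ is an odd matrix for large $n$, so $u_1$ is bounded uniformly in $\delta$ and $\theta$. By \eqref{comp}, so is $\Xi_\delta w$. This vector lies in a fixed finite-dimensional space and is meromorphic in $\delta$, so it converges for each $\theta$. The limit minus $u_0$ is a local operator $p$ with $\cS_0p=zp$. Since $\cS_0$ shortens supports, $p\in\End W$, and \eqref{list} applies for almost all $\theta$. Dominated convergence completes the proof.
\end{proof}

\subsection{A sum rule}

\begin{prop}\label{sum}
There are integrable functions $\rho_r$, bounded below by a positive constant on each compact set, such that every $w\in\cQ_{z,M}$ satisfies
\begin{equation}\label{planch}
\|w\|^2=\sum_{r}\int_\RR\rho_r(\theta)\,\|\Phi_rw(\theta)\|^2\,d\theta ,
\end{equation}
where the sum runs over the nodes.
\end{prop}

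\begin{proof}
\emph{Step 1: invariance.} We claim that $\Theta_r(\theta)w=\zeta_rw$ for all real $\theta$, with phases $\zeta_r$ that depend only on $z$. Lemma~\ref{virial} gives this for the first node. Suppose that it holds up to the node $r\neq l/m$. By Lemma~\ref{add} and analytic continuation of \eqref{Xi}, the operator $L_r(\lambda_1,\lambda_2)$ has $(b,\Theta w)=\zeta_r^2(b,w)$ throughout $\Sigma_r^2$. The same is true for $r'$.

Now use $U_\delta$ in \eqref{Xi} and let $\delta\to0$. The term $\Phi_rw$ does not contribute, because $T_n$ only multiplies it by a phase and $b$ is traceless. With $p=j^2/d^2$ we get, for almost all $\theta$,
\[
\zeta_r^2\,w=(1-p)\,\zeta_{r''}\Theta_{r^+}(\theta)w+p\,\zeta_{r'}^2\,w .
\]
The three vectors have the same norm, so strict convexity gives $\Theta_{r^+}(\theta)w=\zeta_r^2\bar\zeta_{r''}w$. By continuity this holds for all $\theta$.

\emph{Step 2: harmonicity.} For $L_r(\lambda_1,\lambda_2)$ consider
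\[
\big(\Xi(\bar\lambda_1,\bar\lambda_2)w,\ \Xi(\lambda_1,\lambda_2)w\big),
\]
which is holomorphic on $\Sigma_r^2$. By Lemma~\ref{add} it equals $C_r(\lambda_1)+C_r(\lambda_2)$ at real points, where $C_r(\theta)=\|\Xi_r(\theta)w\|^2$. Hence $C_r$ extends holomorphically to $\Sigma_r$ and the identity persists. At $(\lambda_1,\lambda_2)=(\theta+it,\theta-it)$ the two vectors in the scalar product are conjugate by $G(t)$. The scalar product is then the squared norm of $\Xi w$ for the unitary of Lemma~\ref{strip}(a).

Thus $I_r=\re C_r$ is a nonnegative harmonic function on $\Sigma_r$, even in $\im\lambda$, and $2I_r(\theta+it)=\|\Xi_\delta w\|^2$. We put $I_r=0$ for initial fractions. Proposition~\ref{edge} and Lemma~\ref{add} give the boundary values, which are attained in $L^1_{\rm loc}$. For $r\ne l/m$ they are
\begin{equation}\label{bc1}
2I_r(\theta\pm it_r)=(1-p)\big(I_{r^+}(\theta)+I_{r''}(\theta)\big)+2p\,I_{r'}(\theta+\tfrac i2\kappa_r)+\|\Phi_rw\|^2,
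\end{equation}
and for $r=l/m$ they are
\begin{equation}\label{bc2}
2I_r(\theta\pm it_r)=\frac{2j}m\,I_{r'}(\theta)+\frac{2j'}m\,I_{r''}(\theta)+\|\Phi_rw\|^2 .
\end{equation}

\emph{Step 3: a Liouville argument.} A nonnegative harmonic function on $\Sigma_r$ is the Poisson integral of its boundary measure plus nonnegative multiples of $\re e^{\pm\pi\lambda/2t_r}$ \cite{widder}. With \eqref{bc1} and Harnack's inequality, this gives $I_r(\theta)\ge cI_{r^+}(\theta)$. By Lemma~\ref{infty}, every $I_r$ is therefore $o(e^{2|\theta|})$ on the real line, and by Harnack's inequality on each interior line. Since $\pi/2t_r\ge2$, the exponential terms are absent.

Collect the finitely many functions $I_r(\theta)$ and $I_{r'}(\theta+\frac i2\kappa_r)$ that belong to nodes into a vector $\mm I$. The Poisson formula now reads
\[
\mm I=\mathsf K\,\mm I+\mathsf P\,\mm f,\qquad f_r=\|\Phi_rw\|^2,
\]
where $\mathsf K$ and $\mathsf P$ are matrices of convolutions with nonnegative integrable kernels. Each row of $\mathsf K$ has total mass at most one. Mass is lost at a node with an initial parent, and such a node is reached from any other by passing to parents. Hence $\mathsf K^n\mm 1\to0$ geometrically.

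Next put
\[
\chi_r=\cos\kappa_r-\frac{\cot\eta}{d}\sin\kappa_r=\frac2d\sum_{k=1}^{d-1}|s_ks_{d-k}| ,
\]
where the second equality uses \eqref{farey}. This number is positive for nodes and zero for initial fractions. The addition formulas show that the harmonic functions $\chi_r\re\cosh2\lambda$ satisfy \eqref{bc1} and \eqref{bc2} without the last term. They are positive on $\Sigma_r$, so the vector $\boldsymbol\chi$ formed from them obeys $\mathsf K\boldsymbol\chi\le\boldsymbol\chi$.

For every $\epsilon>0$ the growth bound gives $\mm I\le\epsilon\boldsymbol\chi+C_\epsilon\mm 1$. Consequently $\mathsf K^n\mm I\to0$ pointwise, and $\mm I=\sum_n\mathsf K^n\mathsf P\,\mm f$. Evaluating at $I_{1/2}(0)=\|w\|^2$ yields \eqref{planch}. The weights are integrable because the masses are summable. They are locally bounded below because every node is reached from $1/2$ by steps $r\to r^+$.
\end{proof}

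\subsection{Proof of Theorem~\ref{main}}

The maps $\Phi_r$ respect the magnetization and the spin flip. By \eqref{list}, they all vanish on a sector $(z,M)\neq(1,0)$ unless $z=q^m$ and $M=\pm m$. Together with \eqref{planch}, this proves (i).

In the sectors of (ii) and (iii) only the last node contributes, and $\Phi_{l/m}w$ is a scalar function times a fixed matrix. That matrix is the map $W_-\to W_+$ in (ii), and the difference of the projections onto $W_\pm$ in (iii). So each of these sectors is embedded isometrically in $L^2(\rho_{l/m}\,d\theta)$, by a map that we call $\Phi$. It remains to show that the known charges have dense image.

Let $w_\lambda$ be $X(\lambda)$ or $Z(\lambda)$. We claim that
\begin{equation}\label{cov}
\Phi w_\lambda(\theta)=\Phi w_0(\theta-\lambda).
\end{equation}
The basis used for $U_\delta$ does not depend on $\theta$. So it suffices to show, for traceless $y\in\End W$, that $(y,\Xi(\lambda_1,\lambda_2)w_\lambda)$ is unchanged by a common real shift of $\lambda,\lambda_1,\lambda_2$. By analyticity we may take $\lambda_1,\lambda_2$ real.

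Iterate \eqref{cocycle} and pair it with $\beta y$. This vector is orthogonal to $\alpha\cK$, and $\tau^{*n}\beta y\to0$ exponentially. With $\phi_n$ as in section~\ref{sec:constr}, we get
\[
(y,\Xi w_\lambda)=\zeta_{l/m}^2\sum_{x\ge0}z^x(\beta y,\tau^xw_\lambda)=\zeta_{l/m}^2\lim_{n\to\infty}F_n,\qquad F_n=(T_nyT_n^{-1},\phi_n).
\]
By (F1), the derivation $i[\sum_{x<n}x\,h_{x,x+1},\cdot\,]$ acts on both arguments of $F_n$ as $c_0(n\partial_n-\sum_x\partial_x)$. This derivation is skew, so $\sum_x\partial_xF_n=n\,\partial_nF_n$.

If $T_{n-1}yT_{n-1}^{-1}$ is replaced by its partial trace over $W$, then $F_n$ no longer depends on the rapidities at site $n$. The error of this replacement is exponentially small, while $\phi_n$ and $\partial_n\phi_n$ have norm $O(\sqrt n)$. Hence $n\,\partial_nF_n\to0$, locally uniformly in the shift. This proves \eqref{cov}.

Now let $f$ be $\Phi X(0)$ in case (ii), and $\Phi(Z(1)-Z(0))$ in case (iii). By \eqref{gram} and \eqref{cov}, $f\neq0$ and
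\[
\int\rho_{l/m}(\theta)\,|f(\theta-\lambda)|^2\,d\theta\le Ce^{-2|\lambda|}.
\]
So $f$ is integrable against $e^{|\theta|/2}$. Its Fourier transform is therefore analytic and has only isolated zeros. If $g\in L^2(\rho_{l/m}\,d\theta)$ is orthogonal to all translates of $f$, then the integrable function $g\rho_{l/m}$ has zero Fourier transform, and $g=0$. The image of the known charges is thus dense. This proves (ii) and (iii).\hfill$\square$

\section{Applications}

Theorem~\ref{main} turns the Mazur--Suzuki bounds into equalities, and they can be evaluated in closed form. Consider the probability density
\[
\rho(\theta)=\frac m\pi\,\frac{\sin(\pi/m)}{\cosh2\theta+\cos(\pi/m)}
=\frac m{2\pi i}\Big(\tanh\big(\theta+\tfrac{i\pi}{2m}\big)-\tanh\big(\theta-\tfrac{i\pi}{2m}\big)\Big).
\]
Shifting the contour by $i\pi/m$ and collecting two residues gives
\[
\int\frac{\rho(\theta)\,d\theta}{\cosh m(\lambda-\theta)\cosh m(\lambda'-\theta)}=\frac{\tanh\lambda-\tanh\lambda'}{\sinh m(\lambda-\lambda')} .
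\]
Comparing with \eqref{gram}, we see that
\begin{equation}\label{model}
X(\lambda)\mapsto\frac{\sin\eta}{\sqrt2}\sech m(\lambda-\theta),\qquad Z(\lambda)\mapsto\tanh m(\lambda-\theta)
\end{equation}
define isometries from the spaces in (ii) and (iii) into $L^2(\rho\,d\theta)$. They are onto, by the density argument just given.

Let $a$ be a local operator of charge $m$, take $z=q^m$, and put $\mathsf a(\lambda)=(X(\lambda),\hat a)$ for real $\lambda$. This is a polynomial in $\tanh\lambda$ and $\sech\lambda$, divisible by $\sech^2\lambda$, and we continue it analytically. If $g$ is the image of $\mathbb P\hat a$ under \eqref{model}, then $\mathsf a$ is the convolution of $\rho g$ with $2^{-1/2}\sin\eta\,\sech m\theta$. This is the Fredholm problem of Ref.~\cite{ZMP}, written on the real line. The Fourier transform of $\sech m\theta$ at frequency $k$ is $\pi/(m\cosh(\pi k/2m))$, so
\[
\frac{\sqrt2\,\pi\sin\eta}m\,\rho(\theta)g(\theta)=\mathsf a\big(\theta+\tfrac{i\pi}{2m}\big)+\mathsf a\big(\theta-\tfrac{i\pi}{2m}\big).
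\]
By \eqref{drude} the exact Drude weight is
\begin{equation}\label{exact}
\mathcal D_{q^m}(a)=\frac{m^2}{2\pi^2\sin^2\eta}\int_\RR\frac{\big|\mathsf a(\theta+\frac{i\pi}{2m})+\mathsf a(\theta-\frac{i\pi}{2m})\big|^2}{\rho(\theta)}\,d\theta .
\end{equation}
Operators of charge $-m$ follow by spin flip. For all other $(z,M)\ne(1,0)$ the weight is zero, and different charges contribute additively.

\begin{exm}
Let $a=\sigma^x\otimes\sigma^x\otimes\sigma^x$, whose components have charges $\pm1$ and $\pm3$. For $m=3$ the component $\sigma^+\otimes\sigma^+\otimes\sigma^+$ has $\mathsf a(\lambda)=\pm\frac{3\sqrt3}{64}\sech^3\lambda$. Adding the contribution of its spin flip, we obtain from \eqref{exact}
\[
\mathcal D_z(a)=\frac{27\sqrt3}{64\pi}-\frac18\qquad\text{for }(\Delta,z)=(-\tfrac12,1)\text{ and }(\tfrac12,-1).
\]
For every other $|\Delta|<1$ and $z$ the weight vanishes. The semicyclic contribution at $\Delta=-1/2$ was studied in Ref.~\cite{MBJ}. Theorem~\ref{main} shows that there is no other.
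\end{exm}

\begin{exm}
The spin current $J=i(\sigma^+\otimes\sigma^--\sigma^-\otimes\sigma^+)$ is odd under spin flip, and \eqref{Z} gives $(Z(\lambda),J)=-\frac12\sin\eta\,\sech^2\lambda$. Letting $\lambda'\to\infty$ in \eqref{gram} and \eqref{model} gives $\int\rho(\theta)\tanh m(\lambda-\theta)\,d\theta=\tanh\lambda$. Differentiating this identity shows that the image of $\mathbb PJ$ is $-\frac12\sin\eta\;\rho'/\rho$. Hence
\[
\mathcal D_1(J)=\frac{\sin^2\eta}4\int\frac{\rho'^2}{\rho}\,d\theta=\frac{\sin^2(\pi l/m)}{2\sin^2(\pi/m)}\Big(1-\frac m{2\pi}\sin\frac{2\pi}m\Big).
\]
Up to the normalization of the current, this is the lower bound of Ref.~\cite{PI}. It is therefore the exact infinite-temperature spin Drude weight at every root of unity.
\end{exm}

\section{Conclusion}

Throughout $|\Delta|<1$ and at infinite temperature, the semicyclic charges account for all extensive conserved quantities that change the magnetization or carry momentum. At roots of unity the highest-weight charges account for all neutral ones that are odd under spin flip. The corresponding Drude weights are given exactly by the formulas of section 5.

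Several cases are not covered. At roots of unity, the sum rule \eqref{planch} parametrizes the neutral, spin-flip even conserved quantities by finitely many functions, but we have not identified them with the span of the known charges. For irrational $\eta/\pi$ the neutral sector, and with it the spin Drude weight, would require an infinite set of nodes, as would the regime $|\Delta|\ge1$. Finally, the proof relies on the tracial state and does not apply at finite temperature.

\end{document}
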